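\documentclass[11pt]{amsart}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\FM}{\phi_{\mathrm{FM}}}
\newcommand{\dbar}{\bar{\partial}}

\begin{document}
\title[Koszul complexes and Fourier--Mukai transforms]{Koszul complexes and the Fourier--Mukai/Decomposition correspondence}
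\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an integrable system $\pi:M\to B$, Maulik, Shen, and Yin conjectured that the Fourier--Mukai transform of $\Omega^k_M$ agrees, formally along the zero section, with the associated graded of the $k$-th Hodge module of $\pi$. They proved that this transform is Cohen--Macaulay with the expected support, and they established the conjecture for smooth fibrations and for nodal elliptic surfaces over a non-proper curve.

We give a short proof of these three theorems. The main observation is that, along the zero section, the Poincar\'e bundle is absorbed by the Koszul complex of the Hamiltonian vector fields. Together with the relative Hard Lefschetz theorem, this proves the conjecture for every integrable system.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

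\subsection{The correspondence}
All varieties are over $\BC$. As in \cite{MSY}, an \emph{integrable system} is a projective Lagrangian fibration
\[
\pi:(M,\sigma)\to B,\qquad \dim M=2\dim B=2n,
\]
with $M$ and $B$ nonsingular, with integral geometric fibers, and with a section $s:B\to M$. It gives rise to two collections of objects indexed by $0\le k\le 2n$.

The first lives on $P=\Pic^0(M/B)$. Let $\CL$ be the universal line bundle on $M\times_BP$, trivialized along $s$, and let $K_B$ be the canonical bundle of $B$. The transform of Arinkin--Fedorov \cite{AF} sends $\Omega_M^k$ to
\[
\FM(\Omega^k_M)=R\pr_{P*}(\pr_M^*\Omega_M^k\otimes\CL^\vee)\otimes K_B^\vee[n]\in D^b\mathrm{Coh}(P).
\]
The second lives on $T^*B$. The perverse sheaf $P_k={}^{\mathfrak p}\mathcal H^k(R\pi_*\BQ_M[n])$ is a Hodge module, and its filtered left $\mathcal D$-module has an associated graded
\[
\gr(P_k)\in\mathrm{Coh}(T^*B).
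\]

A relatively ample line bundle $\Theta$ on $M$ identifies the formal neighborhoods of the zero sections of $P$ and $T^*B$ (Section \ref{sec:groups}). We write $\hat B$ for both. Let $R_b\subset P_b$ be the maximal connected affine subgroup. The union $\Delta=\bigcup_bR_b$ is constructible, and $\Lambda'\subset P$ denotes the union of the $n$-dimensional irreducible components of its closure.

\begin{thm}\label{main}
For every integrable system, every $\Theta$, and every $0\le k\le 2n$, the following hold.
\begin{enumerate}
\item[(a)] $\FM(\Omega_M^k)$ is a Cohen--Macaulay sheaf of dimension $n$ on $P$, placed in degree $0$.
\item[(b)] There is an isomorphism $\FM(\Omega_M^k)|_{\hat B}\simeq\gr(P_k)|_{\hat B}$ in $\mathrm{Coh}(\hat B)$.
\item[(c)] Every irreducible component of the support of $\FM(\Omega_M^k)$ which meets the zero section lies in $\Lambda'$.
\end{enumerate}
\end{thm}

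Parts (a) and (c) give \cite[Theorem 0.3]{MSY}. Part (b) is \cite[Conjectures 0.1 and 1.5]{MSY}. It is proved there when $\pi$ is smooth \cite[Theorem 0.4]{MSY}, and when $n=1$, the curve $B$ is not proper, and the singular fibers are nodal \cite[Theorem 0.5]{MSY}.

\subsection{A complex of Fourier--Mukai transforms}
We treat all $k$ together. A covector $\xi\in T_b^*B$ defines a vector field $v_\xi$ along the fiber $M_b$ by $\iota_{v_\xi}\sigma=\pi^*\xi$. These form a tautological vector field $v$ on $M\times_BT^*B$, linear in $\xi$. Put $C_k=\FM(\Omega^k_M)|_{\hat B}$.

\begin{thm}\label{complex}
Contraction with $v$ defines a complex of coherent sheaves
\[
C_{2n}\xrightarrow{\ \delta\ }C_{2n-1}\xrightarrow{\ \delta\ }\cdots\xrightarrow{\ \delta\ }C_0
\]
on $\hat B$, whose homology at $C_k$ is isomorphic to $\gr(P_{2n-k})|_{\hat B}$.
\end{thm}

The proof is the identity
\[
e^{-\omega}\,(\dbar+\iota_v)\,e^{\omega}=(\dbar+\iota_v\omega)+\iota_v ,
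\]
where $\omega$ represents $c_1(\Theta)$. The operator $\dbar+\iota_v$ computes the sheaves $\gr(P_k)$, while $\dbar+\iota_v\omega$ is the Dolbeault operator of $\CL^\vee$.

Since $\sigma$ gives $C_k\simeq C_{2n-k}$, Theorem \ref{main}(b) follows once we know that $\delta=0$. For smooth fibrations and for all surfaces this takes a few lines (Corollary \ref{special}). In general it follows from relative Hard Lefschetz (Section \ref{sec:general}).

\subsection{Relations to other work}

\subsubsection{The original proofs}
In \cite{MSY}, the two sides of (b) are built as iterated extensions and the extension classes are compared. This uses the Katz--Oda theorem, the Donagi--Markman cubic, Pontryagin products, and, for nodal fibers, Deligne's canonical extension and a classification of certain filtered sheaves. Theorem \ref{complex} replaces all of these steps, and no singular fiber has to be analyzed. We use no result of \cite{MSY}.

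For (a) we keep the strategy of \cite{A,AF,MSY}, which bounds the support by translation invariance. We carry it out by restricting to a closed orbit and taking a determinant, in the spirit of Mukai's treatment of homogeneous bundles \cite{Mu}. This avoids derived exterior powers and the structure theory of \cite[Sections 4 and 5]{AF}. Unlike \cite{MSY}, we deduce (c) from (b).

\subsubsection{Schnell's theorem}
The closest later work is \cite{Sch}. For any Lagrangian fibration, Schnell proves a form of the correspondence in which the Fourier--Mukai transform is replaced by the BGG correspondence, and $R\pi_*\Omega_M^k$ by its associated graded for the perverse filtration. The ideas of combining all $k$, and of using $\sigma$ and $\omega$ to pass between the operators $\pi^*\xi\wedge$, $\iota_v$, and $\iota_v\omega$, come from that paper. We do not use its results. Conjugating by $e^\omega$ lets us reach the transform itself, without taking a perverse associated graded. We are not aware of an earlier proof of (b) in general.

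\subsubsection{Vector fields and line bundles}
The Koszul complex of a vector field was studied by Carrell--Lieberman \cite{CL}. The vanishing of $\delta$ is a relative and twisted analogue of their degeneration theorem, which rests on Deligne's Lefschetz argument \cite{D}. Exponentiating $\omega$ is a familiar device in equivariant localization. The linearization of the Poincar\'e bundle goes back to Green--Lazarsfeld \cite{GL}.

\section{Integrable systems and Hodge modules}

\subsection{Overview}
We state the geometric and Hodge-theoretic inputs, and we normalize $\Theta$.

\subsection{The groups $A$ and $P$}\label{sec:groups}
The map $\pi$ is smooth along $s$. Its fibers are integral, so they all have dimension $n$ and $\pi$ is flat. In particular $P$ is a separated $B$-scheme \cite{K}. We use three results of Arinkin--Fedorov. The first two are needed to state Theorem \ref{main}, and the third is used only in Corollary \ref{special}.
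\begin{enumerate}
\item[(i)] The smooth locus $A\subset M$ of $\pi$ is a commutative $B$-group scheme with unit $s$. Its addition extends to an action $\mu:A\times_BM\to M$ \cite[Proposition 8.7]{AF}.
\item[(ii)] $P$ is smooth over $B$, and $\kappa:A\to P$, $a\mapsto a^*\Theta\otimes\Theta^{-1}$, is an \'etale homomorphism \cite[Corollaries 2.7 and 7.7]{AF}.
\item[(iii)] $\FM(\CO_M)$ is the structure sheaf of the zero section \cite[Theorem 1 and Corollary 2.7]{AF}.
\end{enumerate}
The fibers of $P$ are connected, so $\kappa$ is surjective.

As $\pi$ is Lagrangian, the fields $v_\xi$ are killed by $d\pi$. The map $\xi\mapsto v_\xi(s(b))$ identifies $T^*B$ with $\mathrm{Lie}(A/B)$, and $v_\xi$ is the infinitesimal action of $\xi$. The last claim holds on the smooth fibers, which are abelian varieties, and hence everywhere by density. The holomorphic map
\[
\kappa\circ\exp:T^*B\to P
\]
is a local isomorphism. Its completion along the zero section is algebraic, and it is the identification of formal neighborhoods used in Theorem \ref{main}. The sheaves $\gr(P_k)$ are graded, hence invariant under dilations of $T^*B$. We are therefore free to rescale this identification by a nonzero constant.

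\begin{lem}\label{sym}
We may assume that $[-1]^*(\Theta|_A)\simeq\Theta|_A$.
\end{lem}

\begin{proof}
Since $M$ is nonsingular, $[-1]^*(\Theta|_A)$ extends to a line bundle $\Theta'$ on $M$. The bundle $\Theta'\otimes\Theta^{-1}$ lies in $\Pic^0$ on the smooth fibers. It is then numerically trivial on all fibers, because $\Pic^\tau(M/B)$ is closed in $\Pic(M/B)$ \cite[Section 9.6]{K}. So $\Theta\otimes\Theta'$ is relatively ample, and it is symmetric on $A$. Replacing $\Theta$ by it doubles $\kappa$ on the smooth fibers, hence everywhere. This rescales the identification by $2$.
\end{proof}

We make this assumption from now on.

\subsection{Hodge modules}
Let $S=\Sym\,T_B$ be the algebra of functions on $T^*B$. Wedge product with the tautological covector defines a complex
\[
\CK=\bigl(\Omega_M^\bullet\otimes\pi^*S,\ \pi^*\xi\wedge\bigr),
\]
with $\Omega^p_M$ in degree $p$.

\begin{thm}[Laumon, Saito]\label{saito}
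\leavevmode
\begin{enumerate}
\item[(i)] There are isomorphisms of $S$-modules $R^{n+k}\pi_*\CK\simeq\gr(P_k)\otimes K_B$.
\item[(ii)] For $i\ge0$, the $i$-th power of cup product with $c_1(\Theta)\in H^1(M,\Omega_M^1)$ is an isomorphism $R^{2n-i}\pi_*\CK\to R^{2n+i}\pi_*\CK$.
\end{enumerate}
\end{thm}

These are general facts about projective morphisms of nonsingular varieties, and they do not involve $\sigma$. Part (i) is Laumon's formula for the graded direct image \cite{L}, combined with Saito's strictness theorem; see also \cite[Theorem 2.4]{PS}. Part (ii) is the associated graded of the relative Hard Lefschetz theorem. Saito's two results are in \cite[Th\'eor\`eme 5.3.1]{Sa}.

\section{Fourier--Mukai I: the Cohen--Macaulay property}

\subsection{Overview}
We prove Theorem \ref{main}(a) by bounding the dimension of the support. For each closed point $b\in B$, choose a closed $A_b$-orbit $Y_b\subset M_b$. It is a projective quotient of $A_b$, hence an abelian variety. Let
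\[
\res_b:P_b\to\Pic^0(Y_b)
\]
be the restriction map.

\subsection{Closed orbits}

\begin{lem}\label{dim}
Let $Z\subset P$ be constructible. If $\res_b(Z\cap P_b)$ is countable for every $b$, then $\dim Z\le n$.
\end{lem}

\begin{proof}
Put $e(b)=\dim Y_b$. Since $\Theta|_{Y_b}$ is ample, $\res_b\circ\kappa$ is surjective, so the fibers of $\res_b$ have dimension $n-e(b)$. A countable constructible set is finite. Hence $\dim(Z\cap P_b)\le n-e(b)$.

The tangent space to $Y_b$ at a point $y$ consists of the vectors $v_\xi(y)$, so $e(b)$ is the rank of $d\pi_y$. By generic smoothness \cite[III.10.6]{H}, the points with $e(b)\le e$ lie in a closed subset of dimension at most $e$. Thus the locus where $\dim(Z\cap P_b)\ge i$ has dimension at most $n-i$.
\end{proof}

\begin{prop}\label{count}
Let $\CE=\Omega_M^k|_{M_b}$. The line bundles $L\in P_b$ with $H^*(M_b,\CE\otimes L)\ne0$ have countable image under $\res_b$.
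\end{prop}

\begin{proof}
Choose an affine open $O'\subset A$ meeting $A_b$, and a section of $\Omega^1_{O'}\to\Omega^1_{O'/B}$. Put $X=O'\times_BM$. Since $(\pr_1,\mu)$ is an automorphism of $X$ over $O'$, we have exact sequences
\[
0\to f^*\Omega_M^1\to\Omega^1_X\to\pr_1^*\Omega^1_{O'/B}\to0
\]
for both $f=\pr_2$ and $f=\mu$. The chosen section gives one subbundle of $\Omega_X^1$ which splits both. Therefore $\mu^*\Omega_M^1\simeq\pr_2^*\Omega_M^1$. In particular, with $O=O'\cap A_b$,
\[
\mu^*\CE\simeq\pr_2^*\CE\quad\text{on }O\times M_b .
\]

Since $\kappa$ is a surjective homomorphism, we have $a^*L\simeq L$ for all $a\in A_b$ and $L\in P_b$. Let $o:O\to Y_b$ be the orbit map of a point. The seesaw theorem gives $\mu^*L\simeq\pr_1^*o^*L\otimes\pr_2^*L$. Computing $R^j\pr_{1*}\mu^*(\CE\otimes L)$ in two ways, we get
\[
H\otimes\CO_O\simeq H\otimes o^*L,\qquad H=H^j(M_b,\CE\otimes L).
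\]
If $H\neq0$, taking determinants shows that a positive power of $\res_b(L)$ lies in the kernel of $o^*:\Pic^0(Y_b)\to\Pic(O)$.

It remains to see that this kernel is countable. Extend the dominant map $o$ to a nonsingular projective compactification $\overline O$. Then $\Pic^0(Y_b)\to\Pic(\overline O)$ has finite kernel, and the kernel of $\Pic(\overline O)\to\Pic(O)$ is generated by the finitely many boundary divisors.
\end{proof}

\subsection{Proof of Theorem \ref{main}(a)}
By base change, Proposition \ref{count}, and Lemma \ref{dim}, the support of $\FM(\Omega_M^k)$ has codimension at least $n$ in the nonsingular $2n$-fold $P$. The map $\pr_P$ is flat and projective of relative dimension $n$. So $\FM(\Omega_M^k)$ is locally a complex of finite free modules in degrees $[-n,0]$. By the acyclicity lemma \cite{PSz}, such a complex, if exact outside codimension $n$, is a resolution of its $H^0$. This sheaf has projective dimension at most $n$ and codimension at least $n$. By the Auslander--Buchsbaum formula it is Cohen--Macaulay of codimension $n$ wherever it is nonzero.

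Finally, it is not the zero sheaf: on a smooth fiber, $\Omega_M^k$ is an iterated extension of trivial bundles, and so has a nonzero section.\qed

\section{Fourier--Mukai II: the Koszul complex}

\subsection{Overview}
We prove Theorem \ref{complex} and deduce (b) for smooth fibrations and surfaces. Let $\hat M=M\times_B\hat B$. This formal scheme has underlying space $M$ and structure sheaf $\prod_m\pi^*\Sym^mT_B$. Fix transition functions $g_{\alpha\beta}$ for $\Theta$ on an open cover $\{U_\alpha\}$ of $M$.

\subsection{The Poincar\'e bundle}

\begin{lem}\label{poincare}
The line bundle $\CL|_{\hat M}$ has transition functions $\exp(\iota_v\,d\log g_{\alpha\beta})$.
\end{lem}

\begin{proof}
Let $\CN$ be the line bundle with these transition functions. The exponent is linear in $\xi$, so $\CN$ is classified by a homomorphism of formal groups from the completion of $T^*B$ to that of $P$. To first order in $\xi$, the cocycle is $1+v(g_{\alpha\beta})/g_{\alpha\beta}$, which is the cocycle of $\exp(v)^*\Theta\otimes\Theta^{-1}$. In characteristic $0$ a homomorphism of formal groups is determined by its differential. Hence the classifying map is $\kappa\circ\exp$.

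It remains to check that $\CN$ is trivial along $s$. Its restriction is the exponential of the image of $c_1(\Theta|_A)$ under
\[
H^1(A,\Omega_A^1)\to H^1(B,s^*\Omega^1_{A/B})=H^1(B,T_B).
\]
Inversion fixes $c_1(\Theta|_A)$ by Lemma \ref{sym}, and it acts by $-1$ on the target. So this image is zero.
\end{proof}

\subsection{An algebraic Dolbeault resolution}
Since $B$ need not be proper, we use an algebraic substitute for smooth forms. By the Jouanolou--Thomason trick \cite[Proposition 4.4]{W}, there is a torsor $\rho:J\to M$ under a vector bundle such that $J$ is affine. Put
\[
\CA^{p,q}=\Omega_M^p\otimes\rho_*\Omega^q_{J/M},
\]
and write $\dbar$ for the relative de Rham differential of $J/M$. Then $\CA=\bigoplus\CA^{p,q}$ is a graded-commutative algebra, on which $\dbar$ and contractions with vector fields on $M$ act as anticommuting odd $\CO_M$-linear derivations.

By the polynomial Poincar\'e lemma, $\CA^{p,\bullet}$ is a resolution of $\Omega_M^p$. For $U\subset B$ affine, $\rho^{-1}\pi^{-1}(U)$ is affine, so $\CA^{p,q}$ has no higher cohomology on $\pi^{-1}(U)$. Both statements persist for the completions $\hat\CA^{p,q}=\prod_m\CA^{p,q}\otimes\pi^*\Sym^mT_B$.

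As $H^1(M,\CA^{1,0})=0$, there are $\theta_\alpha\in\CA^{1,0}(U_\alpha)$ with $\theta_\alpha-\theta_\beta=d\log g_{\alpha\beta}$. The forms $\dbar\theta_\alpha$ glue to a closed form $\omega\in\Gamma(M,\CA^{1,1})$, which represents $c_1(\Theta)$ up to a nonzero constant. We write $\iota_v\omega$ also for multiplication by this $(0,1)$-form. On $U_\alpha$ we have
\[
\dbar+\iota_v\omega=e^{\iota_v\theta_\alpha}\,\dbar\,e^{-\iota_v\theta_\alpha}.
\]
By Lemma \ref{poincare}, the local solutions $e^{\iota_v\theta_\alpha}$ are frames of $\CL^\vee|_{\hat M}$. Consequently
\begin{equation}\label{resolution}
(\hat\CA^{p,\bullet},\ \dbar+\iota_v\omega)\quad\text{is a resolution of}\quad\Omega_M^p\otimes\CL^\vee|_{\hat M}.
\end{equation}

\subsection{Proof of Theorem \ref{complex}}
For an affine open $U\subset B$, put $\hat\sA=\Gamma(\pi^{-1}U,\hat\CA)$ and grade it by $q-p$. The form $\omega$ is even, closed, nilpotent, and of degree $0$ for this grading. Hence
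\begin{equation}\label{conj}
D:=e^{-\omega}(\dbar+\iota_v)e^{\omega}=(\dbar+\iota_v\omega)+\iota_v .
\end{equation}
We compute the cohomology of $(\hat\sA,D)$ from each of these two expressions.

The form $\sigma$ and the volume form $\sigma^n$ give isomorphisms $\Omega_M^p\simeq\wedge^pT_M\simeq\Omega_M^{2n-p}$, which carry $\pi^*\xi\wedge$ to $v\wedge$ and then to $\iota_v$. So $(\Omega_M^\bullet\otimes\pi^*S,\iota_v)$, with $\Omega_M^p$ in degree $-p$, is isomorphic to $\CK[2n]$. This is a complex of graded $S$-modules, and completing replaces the sum of its graded pieces by their product. The first expression in \eqref{conj} and Theorem \ref{saito}(i) therefore give
\begin{equation}\label{total}
H^{n-k}(\hat\sA,D)\simeq\Gamma\bigl(U,\gr(P_{2n-k})|_{\hat B}\otimes K_B\bigr).
\end{equation}

By the second expression, the subspaces $F_k=\hat\sA^{\le k,\bullet}$ are subcomplexes, and $F_k/F_{k-1}$ has differential $\dbar+\iota_v\omega$. By \eqref{resolution}, the theorem on formal functions, and Theorem \ref{main}(a), the only cohomology of this quotient is
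\[
H^{n-k}(F_k/F_{k-1})=\Gamma(U,C_k\otimes K_B).
\]
Thus the spectral sequence of $F_\bullet$ has a single row. Its first differential $\delta$ is induced by $\iota_v$, and the homology of $\delta$ is \eqref{total}. All maps are linear over $\CO_{\hat B}$ and compatible with restriction in $U$, so they glue over $\hat B$.\qed

\subsection{Smooth fibrations and surfaces}

\begin{cor}\label{special}
Theorem \ref{main}\textup{(b)} holds if $\pi$ is smooth, or if $n=1$.
\end{cor}

\begin{proof}
We show that $\delta=0$, using fact (iii) of Section \ref{sec:groups}.

If $\pi$ is smooth, then $\Omega_M^k$ is an iterated extension of vector bundles pulled back from $B$. By the projection formula, $C_k$ is a locally free $\CO_B$-module of rank $\binom{2n}{k}$. Its subquotient $\gr(P_{2n-k})$ has the same rank, for every $k$. So $\delta$ vanishes generically, and hence everywhere.

If $n=1$, the complex is $\CO_B\to C_1\to\CO_B$. Locally $v=\xi v_1$, where $\xi$ is a fiber coordinate on $T^*B$ and $v_1$ is a vector field on $M$. Each differential is thus $\xi$ times the $\CO_{\hat B}$-linear map induced by $\iota_{v_1}$. Both vanish because $\xi$ annihilates $\CO_B$.
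\end{proof}

This proves \cite[Theorems 0.4 and 0.5]{MSY}, with cuspidal fibers and proper base curves now allowed.

\section{The general case}\label{sec:general}

\subsection{Overview}
We show that $\delta=0$ for every integrable system, and then determine the support. The vanishing is local on $B$. We may therefore assume that $B$ is affine and that $\Omega_B^1$ has a basis $\beta_1,\dots,\beta_n$. Write $\xi=\sum\xi_j\beta_j$ and $\iota_v=\sum\xi_j\iota_j$. Put $\sA=\Gamma(M,\CA)$, so that $\hat\sA=\sA[[\xi_1,\dots,\xi_n]]$.

The plan is to lift the cohomology of each quotient $\hat\sA/F_{r-1}$ to $\hat\sA$. We first do this at $\xi=0$, compatibly with the contractions $\iota_j$.

\subsection{A Lefschetz lemma}

\begin{lem}\label{sl2}
Let $m$ be an integer. Let $V=\bigoplus_{i\equiv m\,(2)}V_i$ be a graded vector space with finitely many nonzero pieces, and let $\ell$ be an operator of degree $2$ such that $\ell^i:V_{-i}\to V_i$ is bijective for all $i\geq0$. Then $e^{-\ell}$ induces an isomorphism $V_{\le-m}\to V/V_{<m}$.
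\end{lem}

\begin{proof}
By the primitive decomposition, we may take $V$ to be the polynomials in $z$ of degree at most $d$, with $\ell=\partial_z$ and $z^j\in V_{d-2j}$. Put $a=(d+m)/2$. The claim is trivial unless $0\le a\le d+1$. In that range, $e^{-\ell}V_{\le-m}$ consists of the multiples of $(z-1)^a$, and $V_{<m}$ consists of the multiples of $z^{d+1-a}$. These subspaces are complementary.
\end{proof}

\subsection{Lifting at the zero section}

\begin{prop}\label{lift}
For each $r$, there exist a complex $(\sN,d)$, anticommuting degree one operators $\iota_1,\dots,\iota_n$ on $\sN$ which square to zero and anticommute with $d$, and a chain map $\eta:\sN\to(\sA,\dbar)$ commuting with the $\iota_j$, such that
\[
e^{-\omega}\eta:\sN\to\sA/\sA^{<r,\bullet}
\]
is a quasi-isomorphism. Here $\sA$ is graded by $q-p$.
\end{prop}

\begin{proof}
\noindent\textbf{Step 1: a filtered resolution of $\sA$.}
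Take new variables $x_1,\dots,x_n$, and consider the bounded complex
\[
\sK=\Bigl(\sA[x_1,\dots,x_n],\ \dbar+\sum x_j\,\pi^*\beta_j\wedge\Bigr),
\]
graded by $p+q$. It computes $R\pi_*\CK$. By Theorem \ref{saito}(ii),
\begin{equation}\label{HL}
\omega^i:H^{2n-i}(\sK)\xrightarrow{\ \simeq\ }H^{2n+i}(\sK).
\end{equation}
The vector fields $v_\xi$ are vertical, so $\iota_j(\pi^*\beta_l)=0$. Hence each $\iota_j$ anticommutes with the differential of $\sK$.

Let $\sG=\sK\otimes\wedge(\epsilon_1,\dots,\epsilon_n)$, with $d\epsilon_j=x_j$, be the Koszul complex of the $x_j$ on $\sK$. Setting $x_j=\epsilon_j=0$ gives a quasi-isomorphism $\eta:\sG\to(\sA,\dbar)$ which commutes with $\omega$ and the $\iota_j$. Give $\sA^{p,q}$ \emph{weight} $p$, and give $x_j$ and $\epsilon_j$ weight $-1$. Then $d$ and $\eta$ preserve weights. Write $\sG_w$ for the part of weight $w$.

The canonical truncations of $\sK$ define a finite filtration of $\sG$ by weight-graded subcomplexes,
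\[
T_i\sG=(\tau_{\le2n+i}\sK)\otimes\wedge(\epsilon_1,\dots,\epsilon_n).
\]
On $\sK$, the operators $\iota_j$ and $\omega$ are chain maps, up to sign, of degrees $-1$ and $2$. Therefore
\begin{equation}\label{shifts}
\iota_j(T_i\sG_w)\subset T_{i-1}\sG_{w-1},\qquad \omega(T_i\sG_w)\subset T_{i+2}\sG_{w+1}.
\end{equation}
The complex $\gr_i^T\sG$ is naturally quasi-isomorphic to the Koszul complex of the $x_j$ on $H^{2n+i}(\sK)$. So \eqref{HL} shows that
\begin{equation}\label{HL2}
\omega^i:\gr^T_{-i}\sG_w\to\gr^T_i\sG_{w+i}\quad\text{is a quasi-isomorphism.}
\end{equation}

\medskip
\noindent\textbf{Step 2: the complex $\sN$.}
Regrade $\sG$ by its degree minus twice its weight. This matches the grading $q-p$ on $\sA$, and only finitely many weights occur in each new degree. Define
\[
\sN=\bigoplus_wT_{w-r}\sG_w\ \subset\ \sG .
\]
By \eqref{shifts}, this subcomplex is stable under the $\iota_j$. Since $\eta$ is a weight-preserving quasi-isomorphism which commutes with $\omega$, it remains to prove that
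\begin{equation}\label{psi}
e^{-\omega}:\sN\to\sG/\sG_{<r}
\end{equation}
is a quasi-isomorphism.

Filter $\sG$ by $W_c=\bigoplus_wT_{2w+c}\sG_w$. This filtration is finite in each degree, and it is preserved by $\omega$ because of \eqref{shifts}. So it suffices to treat \eqref{psi} on each $\gr_c^W$. Fix $c$, and put
\[
V_i=H^*(\gr_i^T\sG_w)\quad\text{for } i=2w+c,\qquad m=2r+c.
\]
The summand $V_i$ occurs in the source of \eqref{psi} exactly when $i\le w-r$, that is, when $i\le-m$. It occurs in the target exactly when $w\ge r$, that is, when $i\ge m$. The induced map on cohomology is thus $e^{-\omega}:V_{\le-m}\to V/V_{<m}$. It is bijective by \eqref{HL2} and Lemma \ref{sl2}.
\end{proof}

\subsection{Proof of Theorem \ref{main}(b)}
Equip $\sN[[\xi_1,\dots,\xi_n]]$ with the differential $d+\sum\xi_j\iota_j$. By \eqref{conj}, we have chain maps
\[
\sN[[\xi_1,\dots,\xi_n]]\xrightarrow{\ e^{-\omega}\eta\ }(\hat\sA,D)\longrightarrow\hat\sA/F_{r-1}.
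\]
Modulo $(\xi_1,\dots,\xi_n)$, the composition is a quasi-isomorphism by Proposition \ref{lift}. It is then itself a quasi-isomorphism, since a primitive of any cocycle in its cone can be found order by order in $\xi$.

It follows that $H^*(\hat\sA)\to H^*(\hat\sA/F_{r-1})$ is surjective. So the connecting map $H^*(\hat\sA/F_{r-1})\to H^{*+1}(F_{r-1})$ is zero. The differential $\delta:C_r\to C_{r-1}$ factors through this map, and hence $\delta=0$ for every $r$.

Returning to an arbitrary base, Theorem \ref{complex} now gives
\[
\FM(\Omega_M^k)|_{\hat B}\simeq C_{2n-k}\simeq\gr(P_k)|_{\hat B}.
\]
This proves (b).\qed

\subsection{Proof of Theorem \ref{main}(c)}
Let $\xi\in T^*_bB$ lie in the support of $\gr(P_k)$. The Koszul complex $\CK$ is exact wherever $\pi^*\xi\ne0$. So Theorem \ref{saito}(i) shows that $v_\xi$ vanishes at some $y\in M_b$. Then $\exp(\xi)$ lies in the identity component of the stabilizer of $y$ in $A_b$. This group is affine: it acts faithfully on the integral variety $M_b$, hence on $\CO_{M_b,y}/\mathfrak m_y^N$ for large $N$. Thus $\kappa(\exp\xi)\in R_b$.

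By (b), the local isomorphism $\kappa\circ\exp$ identifies the germs of the supports of $\gr(P_k)$ and $\FM(\Omega_M^k)$ at each point of the zero section. So every component of the latter support which meets the zero section lies in $\overline\Delta$. It has dimension $n$ by (a). Finally, the connected affine group $R_b$ maps trivially to the abelian variety $\Pic^0(Y_b)$, so $\dim\overline\Delta\le n$ by Lemma \ref{dim}. The component is therefore an $n$-dimensional component of $\overline\Delta$, and it lies in $\Lambda'$.\qed

\end{document}
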